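\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Hu}{\mathcal H}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\ass}{\mathfrak a_\infty}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Prim}{Prim}

\title{On the top cohomology of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rational cohomology of the moduli space $\M_g$ vanishes above degree $4g-6$. Chan, Galatius and Payne identified the top weight part of $H^{4g-6}(\M_g)$ and showed that it grows at least exponentially. We describe the whole group: it is dual to the space of solutions of three explicit linear equations in a quadratic algebra on three generators. We also show that for every $k$ the group $H^{4g-5-k}(\M_g)$ is supported on curves of gonality at most $k+2$ and has dimension $O((k+1)^{2g})$. So the growth of $H^{4g-6}(\M_g)$ is exactly exponential, and the homology of Kontsevich's associative Lie algebra grows at most exponentially in each degree.
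\end{abstract}

\section{Introduction}

In \cite{K1,K2} Kontsevich attached to the associative operad an infinite-dimensional Lie algebra $\ass$, whose homology assembles the cohomology of all moduli spaces of punctured curves. A complete proof, for arbitrary cyclic operads, was given by Conant and Vogtmann \cite{CV}. The correspondence reverses degrees. The homology of $\ass$ in a fixed degree records cohomology at a bounded distance from the virtual cohomological dimension, which for $\M_g$ is $4g-5$ \cite{Harer}.

Kontsevich conjectured that each $H_k(\ass)$ is finite-dimensional, and in agreement with this $H^{4g-5}(\M_g;\Q)$ is zero \cite{CFP,MSS}. The conjecture fails in the next degree. Willwacher \cite{W1} had identified the degree zero cohomology of the commutative graph complex with the Grothendieck--Teichm\"uller Lie algebra $\grt$, that is, with the solutions of Drinfeld's pentagon and hexagon equations. Chan, Galatius and Payne \cite{CGP} deduced that the top weight quotient of $H^{4g-6}(\M_g;\Q)$ is dual to the weight $g$ part of $\grt$, which grows exponentially by Brown's theorem \cite{Brown}. Payne and Willwacher \cite{PW} found exponential lower bounds in many further degrees. These results treat one weight at a time and give no upper bound. The ribbon graph complex sees all weights, but already its one-vertex graphs are super-exponential in number.

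In this paper we treat all weights at once. We prove an analogue of Willwacher's theorem for the full group $H^{4g-6}(\M_g;\Q)$: its dual is the space $\K_g$ of cyclically invariant primitive elements $w$ of length $2g+2$ in a certain quadratic algebra which satisfy
\[
w_{123}x_{41}+w_{234}x_{12}+w_{341}x_{23}+w_{412}x_{34}
= x_{34}w_{123}+x_{41}w_{234}+x_{12}w_{341}+x_{23}w_{412}.
\]
For every $k$ we show that $H^{4g-5-k}(\M_g)$ is supported on curves of gonality at most $k+2$, and that
\[
\dim H^{4g-5-k}(\M_g;\Q)\le c_k\,(k+1)^{2g}.
\]
We have not been able to solve the equations defining $\K_g$. In particular, we do not decide whether $H^{4g-6}(\M_g;\Q)$ is larger than its top weight quotient.

The method combines two older ideas. Arbarello \cite{Arb} filtered $\M_g$ by the least order of a meromorphic function with a single pole. It was hoped that the strata would be affine, but they almost never are \cite{AM}. We filter a sphere bundle over moduli space instead. Its strata are circle bundles over Hurwitz spaces, and they satisfy the vanishing theorem that affineness would have given. The second idea is to parametrize such spaces by slits and permutations. This goes back to Fox and Neuwirth and to B\"odigheimer \cite{ABE}, and was carried out for these Hurwitz spaces by Bianchi \cite{Bi1,Bi2}. Our cancellation of cells is a form of the Koszul property of the symmetric groups found by Visy \cite{Visy} (see also \cite{Bi1}). An exponential bound could also be extracted by counting generators in the Ehrenfried complex of \cite{ABE,Visy}, though we have not seen this done, and the case $k=0$ of our bound follows from Broaddus's theorem that the Steinberg module is cyclic \cite{Br}. The relation between these cells and braided coproducts is due to Ellenberg, Tran and Westerland \cite{ETW}. The quadratic algebras are a signed version of Kirillov's three-term algebras \cite{Kir}.

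The paper is arranged as follows. In Section 2 we introduce the algebras and compute the lowest compactly supported cohomology of Hurwitz spaces of any degree. In Section 3 we pass to moduli space and prove the statements on growth and gonality (Theorems~\ref{growth} and~\ref{support}). In Section 4 we specialize to covers of degrees three and four and identify $H^{4g-6}(\M_g)$ (Theorem~\ref{main}). In Section 5 we return to Kontsevich's Lie algebra.

\section{The general case -- Hurwitz spaces}

Throughout the paper $g\ge 2$, and coefficients are rational unless otherwise indicated. Moduli spaces are regarded as orbifolds. A \emph{local system} is an orbifold local system of finite-dimensional rational vector spaces.

\subsection{Review of permutations}

We multiply elements of the symmetric group $\Sigma_d$ from left to right. The \emph{norm} $|\pi|$ is $d$ minus the number of cycles of $\pi$; it is the least length of a word in transpositions with product $\pi$. The \emph{height} of a transposition $(i\,j)$ is $\max(i,j)$. A word in transpositions is \emph{ascending} if its heights strictly increase.

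\begin{lemma}\label{normal}
Every $\pi\in\Sigma_d$ is the product of a unique ascending word, and this word has length $|\pi|$. Any other word of length $|\pi|$ with product $\pi$ has a lexicographically larger sequence of heights.
\end{lemma}

\begin{proof}
If $\pi$ sends $d$ to $i\ne d$, then $\pi\cdot(i\,d)$ lies in $\Sigma_{d-1}$ and has norm $|\pi|-1$. By induction $\pi$ is the product of an ascending word of length $|\pi|$. There are exactly $d!$ ascending words, so this word is unique.

Any other word of length $|\pi|$ with product $\pi$ contains adjacent letters $\sigma\tau$ with the height of $\sigma$ at least that of $\tau$, and $\sigma\neq\tau$ by minimality. If the heights differ, replace this pair by $\tau\cdot(\tau\sigma\tau)$. If they agree, replace it by $(\sigma\tau\sigma)\cdot\sigma$. In both cases the first of the two heights drops. Repeating this leads to the ascending word.
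\end{proof}

\subsection{The algebras $A_d$}

\begin{definition}
The algebra $A_d$ has a generator $x_\tau$ for each transposition $\tau\in\Sigma_d$, and a relation
\[
\sum_{\sigma\tau=\pi}x_\sigma x_\tau=0
\]
for each $\pi$ of norm two. Writing $x_{ij}=x_{ji}$ for $x_{(i\,j)}$, the relations are
\[
x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,\qquad x_{ij}x_{kl}+x_{kl}x_{ij}=0
\]
for distinct indices $i,j,k,l$.
\end{definition}

The monomial $x_{\tau_1}\cdots x_{\tau_m}$ has \emph{length} $m$ and \emph{monodromy} $\tau_1\cdots\tau_m$, and $A_d$ is graded by both. The group $\Sigma_d$ acts by ${}^\pi x_\tau=x_{\pi\tau\pi^{-1}}$. Give $A_d\otimes A_d$ the product
\[
(a\otimes b)(a'\otimes b')=(-1)^{mm'}\,a\,({}^\pi a')\otimes bb',
\]
where $b$ has length $m$ and monodromy $\pi$, and $a'$ has length $m'$. There is a homomorphism
\[
\Delta\colon A_d\to A_d\otimes A_d,\qquad \Delta(x_\tau)=x_\tau\otimes1+1\otimes x_\tau .
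\]
Indeed, the mixed terms in the image of a relation are $\sum_{\sigma\tau=\pi}(x_\sigma\otimes x_\tau-x_{\sigma\tau\sigma}\otimes x_\sigma)$. They cancel because $(\sigma,\tau)\mapsto(\sigma\tau\sigma,\sigma)$ permutes the factorizations of $\pi$. Explicitly,
\begin{equation}\label{coproduct}
\Delta(x_{\tau_1}\cdots x_{\tau_m})=\sum_{J\subset\{1,\dots,m\}}\epsilon(J)\prod_{i\notin J}x_{\rho_i\tau_i\rho_i^{-1}}\otimes\prod_{j\in J}x_{\tau_j}.
\end{equation}
Here $\rho_i$ is the ordered product of the $\tau_j$ with $j\in J$ and $j<i$, and $\epsilon(J)$ is the sign of the shuffle moving $J$ to the end. An element $w$ is \emph{primitive} if $\Delta w=w\otimes1+1\otimes w$.

\subsection{Cells in Hurwitz space}

Fix $d\ge2$. Consider triples $(C,p,f)$, where $C$ is a smooth curve of genus $g$ and $f$ is a holomorphic function on $C-p$ with a pole of order exactly $d$ at $p$. For $D\geq\max(d,2g-1)$ they form a locally closed subset of the vector bundle over $\M_{g,1}$ with fiber $H^0(C,\mathcal O(Dp))$, and we topologize them accordingly. By the Riemann--Hurwitz formula, $f$ has
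\[
N=2g+d-1
\]
critical values in $\C$, counted with multiplicity. The \emph{Hurwitz space} $\Hu_d$ is the $\Sigma_d$-covering of the space of triples obtained by numbering the sheets of $f$ over a half-plane $\operatorname{Re}z\ll0$.

\subsubsection{Arrays}

The critical values of $f$ with a given imaginary part form a \emph{row}. Order the rows from bottom to top, and each row from left to right. From each critical value draw a slit to infinity in the direction $1-i\varepsilon$, where $\varepsilon>0$ is small. Travelling upwards, far to the right, one meets the slits in the order just chosen.

The numbering of the sheets extends over the complement of the slits. Label each critical value by the permutation of the sheets obtained on crossing its slit upwards. The norm of the label is the multiplicity of the critical value.

\begin{definition}
An \emph{array} is a sequence of non-empty rows of non-trivial elements of $\Sigma_d$, such that the norms of the entries add up to $N$ and their product, read row by row, is a $d$-cycle.
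\end{definition}

By the Riemann existence theorem, a point of $\Hu_d$ is the same as an array together with positions for its critical values.

\subsubsection{Limits}

The following description of the topology is classical (compare \cite{Bi2}).

\begin{lemma}\label{limits}
Let $f_0\in\Hu_d$, and choose disjoint closed discs $B_i$ centered at its critical values $z_i$. A sequence $f_n$ in $\Hu_d$ converges to $f_0$ if and only if the critical values of $f_n$ converge, with multiplicity, to those of $f_0$, and for large $n$ the numbered coverings of $\C-\bigcup B_i$ defined by $f_n$ and $f_0$ are isomorphic.
\end{lemma}

\begin{proof}
The conditions are clearly necessary. Suppose they hold. For large $n$ the surface $f_n^{-1}(B_i)$ has the same Euler characteristic and the same number of boundary circles as $f_0^{-1}(B_i)$, so it too is a union of discs.

Take a disc on which $f_0=z_i+v^m$. Extend $f_n$ from the corresponding disc to a branched covering of the plane with no further critical values. This gives a coordinate $u$ in which $f_n=z_i+P_n(u)$, where $P_n$ is monic of degree $m$ with no term in $u^{m-1}$, and the disc is attached to the rest of the curve by $v=P_n(u)^{1/m}=u+O(1/u)$. The only such polynomial with all critical values zero is $u^m$. The critical values of $P_n$ tend to zero, so by homogeneity $P_n\to u^m$. Hence the attaching maps tend to the identity, and the curves and functions converge.
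\end{proof}

Thus the points with a given array form a cell, with coordinates the imaginary parts $y_1<\dots<y_\ell$ of the rows and the real parts of the critical values. Suppose that blocks of consecutive critical values in a row collide, while the rows stay apart. By Lemma~\ref{limits} there is a limit in $\Hu_d$ exactly when, in each block, the norm of the product is the sum of the norms. The array of the limit is then obtained by replacing each block by its product.

\subsection{Cohomology of Hurwitz space}

Let $\Hu_d^\ell\subset\Hu_d$ be the subspace of points with exactly $\ell$ rows. The points with at most $\ell$ rows form a closed subset. Set
\[
F_d(t)=\prod_{j=1}^{d-1}\frac1{1-jt}-1 .
\]
This is the generating function for non-empty words in transpositions with weakly decreasing heights.

\begin{proposition}\label{vanish}
Let $V$ be a local system on $\Hu_d$. Then $H_c^i(\Hu_d^\ell;V)=0$ for $i\ne N+\ell$. Moreover $H_c^i(\Hu_d;V)=0$ for $i\le N$, and for $\ell\geq 1$
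\[
\dim H_c^{N+\ell}(\Hu_d;V)\le \rk V\cdot[t^N]\,F_d(t)^\ell .
\]
\end{proposition}

\begin{proof}
Replacing each entry of an array by its ascending word gives an array of transpositions. Given an array $\nu=(\tau_1,\dots,\tau_N)$ of transpositions with $\ell$ rows, let $Z_\nu$ be the union of the cells which give rise to $\nu$ in this way. An \emph{ascent} of $\nu$ is a pair of neighbors in a row whose heights strictly increase.

By Lemma~\ref{normal}, the arrays occurring in $Z_\nu$ are obtained from $\nu$ by multiplying across an arbitrary set of ascents. By Lemma~\ref{limits}, the critical values therefore identify $Z_\nu$ with the set of all $(y_1,\dots,y_\ell,t_1,\dots,t_N)$ such that $y_1<\dots<y_\ell$, with $t_i\le t_{i+1}$ at ascents and $t_i<t_{i+1}$ at all other pairs of neighbors in a row. If there are $b$ ascents, then
\[
Z_\nu\cong\R^{N+\ell-b}\times[0,\infty)^b .
\]
In particular $V$ is constant on $Z_\nu$. So $H_c^*(Z_\nu;V)$ is zero if $b>0$, and is one copy of the fiber of $V$ in degree $N+\ell$ if $b=0$.

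Compare the arrays $\nu$ first by their number of rows, and then lexicographically by their heights. Consider a point in the closure of $Z_\nu$ but not in $Z_\nu$. Either it has fewer rows, or its array is obtained by multiplying together blocks of $\nu$ which are words of minimal length, at least one of them not ascending. By Lemma~\ref{normal}, in both cases it lies in some $Z_{\nu'}$ with $\nu'$ strictly smaller than $\nu$.

Thus $\Hu_d$ and each $\Hu_d^\ell$ have finite filtrations by closed subsets whose successive differences are disjoint unions of the spaces $Z_\nu$. The proposition follows from the long exact sequences of these filtrations, since at most $[t^N]F_d(t)^\ell$ arrays $\nu$ with $\ell$ rows have no ascent.
\end{proof}

With constant coefficients we can identify the lowest group. Let $A_d^\circ\subset A_d$ be spanned by the monomials of length $N$ whose monodromy is a $d$-cycle.

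\begin{proposition}\label{primitive}
There is a $\Sigma_d$-equivariant isomorphism $H_c^{N+1}(\Hu_d^1)\cong A_d^\circ$. Restriction to $\Hu_d^1$ identifies $H_c^{N+1}(\Hu_d)$ with the space of primitive elements of $A_d^\circ$.
\end{proposition}

\begin{proof}
The top cells of $\Hu_d^\ell$ have dimension $N+\ell$ and correspond to arrays of transpositions. Orient them by the coordinates $(y_1,\dots,y_\ell,t_1,\dots,t_N)$, and write the dual cochain as a tensor product of $\ell$ monomials, one for each row.

A cell of codimension one in $\Hu_d^\ell$ has a single entry $\pi$ of norm two. It is a face of one top cell for each factorization $\pi=\sigma\tau$, always with the same sign. Hence the coboundaries in top degree are exactly the consequences of the defining relations of $A_d$. So $H_c^{N+1}(\Hu_d^1)=A_d^\circ$, and $H_c^{N+2}(\Hu_d^2)$ is a subspace of $A_d\otimes A_d$. By Proposition~\ref{vanish}, $H_c^{N+1}(\Hu_d)$ is the kernel of the connecting map between these two groups.

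Near a top cell $(\tau_1,\dots,\tau_N)$ of $\Hu_d^1$ the critical values are distinct and move freely. One enters $\Hu_d^2$ by raising those indexed by a proper non-empty subset $J$. The slit of a raised point then sweeps over the unraised points to its right, while no slit passes over a raised point. Since the product of the labels does not change, each such crossing changes two adjacent labels $(\sigma,\tau)$ into $(\sigma\tau\sigma,\sigma)$. So we arrive in the cell given by the $J$th term of \eqref{coproduct}. Up to a sign independent of $J$, its incidence number is the sign $\epsilon(J)$ by which the coordinates $t_i$ are reordered. The connecting map is therefore $w\mapsto\pm(\Delta w-w\otimes1-1\otimes w)$.
\end{proof}

\section{The moduli space of curves}

\subsection{A filtration of a sphere bundle}

Fix $D\ge 4g$, and take it larger than any value of $d$ under discussion. Let $E\to\M_{g,1}$ be the complex vector bundle of rank $D-g$ with fiber $H^0(C,\mathcal O(Dp))/\C$, and let $Y=(E-0)/\R_{>0}$ be its sphere bundle. The fibers of $Y$ have dimension at least $6g-1$, and $\M_{g,1}$ has real dimension $6g-4$. So for any local system $V$ the Gysin sequence gives
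\begin{equation}\label{gysin}
H_c^i(\M_{g,1};V)\cong H_c^i(Y;V)\qquad(i\le 6g-4).
\end{equation}

Let $Y_d\subset Y$ be the closed subset of functions with a pole of order at most $d$, and put $T_d=Y_d-Y_{d-1}$. We have
\[
\emptyset=Y_1\subset Y_2\subset\dots\subset Y_D=Y .
\]
The stratum $T_d$ is the quotient of $\Hu_d/\Sigma_d$ by the substitutions $f\mapsto af+b$ with $a>0$ and $b\in\C$. Since $N>d-1$, the critical values of $f$ are not all equal. Hence each orbit contains a unique function whose critical values have mean $0$ and variance $1$. Thus $\Hu_d/\Sigma_d\cong T_d\times\R^3$, and
\begin{equation}\label{strata}
H_c^i(T_d;V)\cong H_c^{i+3}(\Hu_d;V)^{\Sigma_d}.
\end{equation}
By Proposition~\ref{vanish} this group is zero for $i<2g+d-3$.

\begin{proposition}\label{restrict}
For any local system $V$ on $\M_{g,1}$ and any $d\geq1$, the map $H_c^i(\M_{g,1};V)\to H_c^i(Y_d;V)$ is injective for $i\le 2g+d-3$. It is an isomorphism for $i\le\min(2g+d-4,\,6g-4)$.
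\end{proposition}

\begin{proof}
The complement $Y-Y_d$ is filtered by the strata $T_e$ with $e>d$, so $H_c^i(Y-Y_d;V)=0$ for $i\le2g+d-3$. Now use the long exact sequence of the pair $(Y,Y_d)$ and \eqref{gysin}.
\end{proof}

Two standard facts let us pass to ordinary cohomology and to $\M_g$. The first is Poincar\'e duality,
\[
H^j(\M_{g,n};V)^*\cong H_c^{6g-6+2n-j}(\M_{g,n};V^*).
\]
The second is that the proper map $q\colon\M_{g,1}\to\M_g$ induces an injection on $H_c^*(-;V)$. Indeed, if $e$ is the Euler class of the vertical tangent bundle, then $q_*(e\cup q^*\alpha)=(2-2g)\alpha$.

\subsection{Growth}

For $k\ge0$ define
\[
b(g,k)=\sum_{d=2}^{k+2}[t^{2g+d-1}]\,F_d(t)^{k+3-d}.
\]
In the last term the pole nearest to the origin is a simple pole at $1/(k+1)$. The poles of the other terms are further away. Hence $b(g,k)\le c_k(k+1)^{2g}$ for a constant $c_k$ independent of $g$.

\begin{theorem}\label{growth}
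For every $k\ge0$ and every local system $V$ on $\M_g$,
\[
\dim H^{4g-5-k}(\M_g;V)\le b(g,k)\rk V\le c_k\,(k+1)^{2g}\rk V .
\]
The same bound holds for $H^{4g-3-k}(\M_{g,1};V)$ if $V$ is a local system on $\M_{g,1}$.
\end{theorem}

\begin{proof}
The dual of either group embeds in $H_c^i(\M_{g,1};V^*)$ with $i=2g-1+k$. By \eqref{gysin}, the dimension of the latter is at most $\sum_d\dim H_c^i(T_d;V^*)$. We have $i+3=N+\ell$ with $\ell=k+3-d$, so \eqref{strata} and Proposition~\ref{vanish} bound this sum by $b(g,k)\rk V$.
\end{proof}

\begin{corollary}\label{pointed}
For fixed $n\ge1$ and $k\ge0$,
\[
\dim H^{4g-4+n-k}(\M_{g,n})=O\big(g^{n-1}(k+1)^{2g}\big).
\]
For $k<0$ the group is zero.
\end{corollary}

\begin{proof}
The fiber of $\M_{g,n}\to\M_{g,1}$ is the space of $n-1$ distinct ordered points in $C-p$, an iterated bundle of open surfaces. Its cohomology vanishes above degree $n-1$ and has total dimension at most $(2g+n)^{n-1}$. By duality, its compactly supported cohomology groups form local systems $V^j$ which vanish for $j<n-1$.

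The dual of our group is $H_c^{2g-2+n+k}(\M_{g,n})$. By the Leray spectral sequence its dimension is at most that of
\[
\bigoplus_{j\ge0}H_c^{2g-1+k-j}(\M_{g,1};V^{n-1+j}).
\]
The terms with $j>k$ vanish by Proposition~\ref{restrict} with $d=1$, and Theorem~\ref{growth} bounds the others.
\end{proof}

The last statement of the corollary is Harer's vanishing theorem \cite{Harer}.

\subsection{Curves of low gonality}

Let $W_d\subset\M_g$ be the locus of curves which carry a non-constant meromorphic function with a single pole, of order at most $d$. This is Arbarello's closed subvariety \cite{Arb}, and it consists of curves of gonality at most $d$.

\begin{theorem}\label{support}
For every $k\geq0$ and every local system $V$, the restriction
\[
H^{4g-5-k}(\M_g;V)\to H^{4g-5-k}(\M_g-W_{k+2};V)
\]
is zero.
\end{theorem}

\begin{proof}
Put $i=2g-1+k$ and $d=k+2$. By Proposition~\ref{restrict}, the proper map $Y_d\to\M_g$ induces an injection on $H_c^i(-;V^*)$. It factors through $W_d$, so $H_c^i(\M_g;V^*)\to H_c^i(W_d;V^*)$ is injective. Therefore $H_c^i(\M_g-W_d;V^*)\to H_c^i(\M_g;V^*)$ is zero. This is the Poincar\'e dual of the map in the statement.
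\end{proof}

\section{The trigonal case}

\subsection{The space $\K_g$}

We now specialize to constant coefficients and $k=1$. For $w\in A_3$, let $w_{ijk}$ be the image of $w$ under the substitution of indices $1\mapsto i$, $2\mapsto j$, $3\mapsto k$.

\begin{definition}
The space $\K_g$ consists of the elements $w\in A_3$ of length $2g+2$ and monodromy $(1\,2\,3)$ such that
\begin{itemize}
\item[(K1)] $w_{231}=w$;
\item[(K2)] $\Delta w=w\otimes1+1\otimes w$;
\item[(K3)] in $A_4$ one has
\[
w_{123}x_{41}+w_{234}x_{12}+w_{341}x_{23}+w_{412}x_{34}
= x_{34}w_{123}+x_{41}w_{234}+x_{12}w_{341}+x_{23}w_{412}.
\]
\end{itemize}
\end{definition}

We first reduce the problem to the two strata $T_3$ and $T_4$.

\begin{lemma}\label{reduce}
Let $\mathbb H$ be the local system with fiber $H^1(C)$. Then $H_c^{2g-1}(\M_{g,1};\mathbb H)=0$, and
\[
H_c^{2g}(\M_g)\cong H_c^{2g}(\M_{g,1})\cong\ker\big(\delta\colon H_c^{2g}(T_3)\to H_c^{2g+1}(T_4)\big),
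\]
where $\delta$ is the connecting map for the closed subset $T_3\subset T_3\cup T_4$.
\end{lemma}

\begin{proof}
Every point of $Y_2$ has the hyperelliptic involution as an automorphism, and this acts on $\mathbb H$ by $-1$. So $H_c^*(Y_2;\mathbb H)=0$. By Proposition~\ref{restrict}, $H_c^{2g-1}(-;\mathbb H)$ vanishes on $\M_{g,1}$, and hence on $\M_g$. The same proposition with $d=1$ gives $H_c^{2g-2}(\M_g)=0$. The Leray spectral sequence of $q$ now shows that the injection $H_c^{2g}(\M_g)\to H_c^{2g}(\M_{g,1})$ is onto.

By Proposition~\ref{restrict}, $H_c^{2g}(\M_{g,1})\cong H_c^{2g}(Y_4)$. The space $\Hu_2$ is the configuration space of $2g+1$ unordered points in the plane, whose rational cohomology vanishes above degree one \cite{Arn}. By duality and \eqref{strata}, $H_c^i(T_2)=0$ for $i\le4g-3$, and in particular for $i\le2g$. Hence $H_c^{2g}(Y_4)\cong H_c^{2g}(T_3\cup T_4)$. This is the kernel of $\delta$, because $H_c^{2g}(T_4)=0$.
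\end{proof}

\subsection{Boundary map}

A function with a pole of order four has $2g+3$ critical values. The next lemma says that the order of the pole drops to three when one of them escapes to infinity, taking a sheet with it.

\begin{lemma}\label{escape}
Let $(C_0,p_0,f_0)$ have a pole of order three, and let $B$ be a disc about $0$ containing the critical values of $f_0$ in its interior. A sequence $(C_n,p_n,f_n)$ with poles of order four converges to $(C_0,p_0,f_0)$ if and only if
\begin{itemize}
\item[\rm i)] one critical value of $f_n$ tends to infinity, and
\item[\rm ii)] for large $n$ the covering $f_n^{-1}(B)\to B$ is the disjoint union of a single sheet and a three-sheeted covering, and the latter converges to $f_0^{-1}(B)\to B$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose the sequence converges. Then for large $n$ the surface $f_n^{-1}(B)$ has a component of degree three close to $f_0^{-1}(B)$, containing $2g+2$ critical points. The rest has degree one, so it contains none. The same holds for every larger disc, so the remaining critical value tends to infinity.

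Conversely, assume i) and ii). Replace the three-sheeted component by a disc, mapped to $B$ by $v\mapsto v^3$. The result is a covering of genus zero and degree four, with a single pole and a triple zero. In a suitable coordinate it is the polynomial $u^3+\varepsilon_nu^4$. Its non-zero critical value is $-27/(256\,\varepsilon_n^3)$, so $\varepsilon_n\to0$. Thus $C_n$ is obtained by attaching a neighborhood of $u=\infty$ to the three-sheeted component by the map $v=u(1+\varepsilon_nu)^{1/3}$, which tends to the identity. On this neighborhood $f_n=u^3+\varepsilon_nu^4$ tends to $u^3$ as a section of $\mathcal O(4\infty)$. Hence the triples converge.
\end{proof}

An invariant element of $A_3^\circ$ is determined by its component $w$ of monodromy $(1\,2\,3)$, which is subject only to (K1). It is primitive if and only if $w$ is. So by Proposition~\ref{primitive} and \eqref{strata}, $H_c^{2g}(T_3)$ is the space of elements $w$ of length $2g+2$ and monodromy $(1\,2\,3)$ satisfying (K1) and (K2).

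\begin{proposition}\label{boundary}
An element $w\in H_c^{2g}(T_3)$ lies in the kernel of $\delta$ if and only if it satisfies {\rm(K3)}.
\end{proposition}

\begin{proof}
Put $m=2g+2$, and let $R_d\subset T_d$ be the image of $\Hu_d^1$. By Lemma~\ref{escape}, $R_3\cup R_4$ is closed in $T_3\cup T_4$. By Proposition~\ref{primitive}, the restriction $H_c^{2g+1}(T_4)\to H_c^{2g+1}(R_4)=(A_4^\circ)^{\Sigma_4}$ is injective. It therefore suffices to compute the connecting map for $R_3\subset R_3\cup R_4$.

The top cells of $R_3$ and $R_4$ correspond to words in transpositions of lengths $m$ and $m+1$, with product a $3$-cycle and a $4$-cycle respectively, up to simultaneous conjugation. The letters of such a word generate the whole symmetric group, so these cells have no isotropy.

Lift $w$ to a linear combination of words satisfying (K1). Let $W=\sum w_{ijk}$, with one term for each of the eight $3$-cycles $(i\,j\,k)$ in $\Sigma_4$. Write $W(\tau_1,\dots,\tau_m)$ for the coefficient of a word in $W$. It is zero unless all the $\tau_i$ fix a common index.

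By Lemma~\ref{escape}, near a top cell of $R_3$ the space $R_4$ consists of collars of that cell. In these the extra critical value is far to the right or far to the left, and its label joins a fourth sheet to one of the other three. So a top cell $(\tau_1,\dots,\tau_{m+1})$ of $R_4$ has at most two codimension one faces in $R_3$. It has the face $(\tau_1,\dots,\tau_m)$ if these letters fix a common index, and the face $(\tau_2,\dots,\tau_{m+1})$ if those do.

To compare signs, let $s_1,\dots,s_m$ be the gaps between consecutive critical values, so that the cell is $\R_{>0}^m$ modulo scaling. The first face is reached by letting $s_m\to\infty$ with the other gaps fixed, and the second by letting $s_1\to\infty$. Moving $s_1$ past the other coordinates costs $(-1)^{m-1}=-1$. Up to an overall sign, the value of $\delta w$ on the cell is therefore
\[
W(\tau_1,\dots,\tau_m)-W(\tau_2,\dots,\tau_{m+1}).
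\]
In other words, if $X=\sum_\tau x_\tau\in A_4$, then $\pm\delta w$ is the component of $WX-XW$ in $A_4^\circ$.

By equivariance this vanishes if and only if its component of monodromy $(1\,2\,3\,4)$ does. The factorizations of this $4$-cycle into a $3$-cycle and a transposition are
\[
(1\,2\,3\,4)=(1\,2\,3)(4\,1)=(3\,4)(1\,2\,3)
\]
and their images under cyclic permutation of the indices. So that component is the difference of the two sides of (K3).
\end{proof}

\subsection{Isomorphism with the top cohomology}

We can now put the pieces together.

\begin{theorem}\label{main}
For every $g\ge2$ there are isomorphisms
\[
H^{4g-6}(\M_g;\Q)^*\cong H^{4g-4}(\M_{g,1};\Q)^*\cong\K_g .
\]
\end{theorem}

\begin{proof}
By Poincar\'e duality the first two spaces are $H_c^{2g}(\M_g)$ and $H_c^{2g}(\M_{g,1})$. By Lemma~\ref{reduce} both are isomorphic to $\ker\delta$, which is $\K_g$ by Proposition~\ref{boundary}.
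\end{proof}

\begin{corollary}
Let $1<\beta<1.3247\ldots$, where the upper limit is the real root of $t^3-t-1$. For all sufficiently large $g$,
\[
\beta^g\le\dim H^{4g-6}(\M_g;\Q)<4^{g+1}.
\]
\end{corollary}

\begin{proof}
The lower bound is Theorem 1.1 of \cite{CGP}. By Propositions~\ref{vanish} and~\ref{primitive}, the primitive elements of $A_3^\circ$ form a space of dimension at most $[t^{2g+2}]F_3(t)=2^{2g+3}-1$. Half of this space has monodromy $(1\,2\,3)$.
\end{proof}

\section{The associative case, revisited}

Kontsevich's theorem, as proved in Sections 2 and 4 of \cite{CV}, states that
\[
\Prim H_k(\ass;\R)\cong\Prim H_k(\mathfrak{sp}_\infty;\R)\oplus\bigoplus_{r\ge2}P_k^{(r)},
\qquad
P_k^{(r)}=\bigoplus_{\substack{2g+n-1=r\\ g\geq0,\ n\ge1}}H^{2r-2-k}(\M_{g,n};\R)^{\Sigma_n}.
\]
Here $P_k^{(r)}$ is the homology of connected ribbon graphs of rank $r$ with $k$ vertices. The following takes the place of the finiteness conjecture.

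\begin{theorem}
For each $k\ge1$, $\dim P_k^{(r)}=O(k^r)$ as $r\to\infty$. For $r\ge4$, the space $P_2^{(r)}$ is zero if $r$ is odd, and is dual to $\K_g\otimes\R$ if $r=2g$.
\end{theorem}

\begin{proof}
The cohomology of $\M_{0,n}$ vanishes above degree $n-3$, and that of $\M_{1,n}$ above degree $n$ \cite{Harer}. So genus zero and genus one do not contribute when $r>k+1$. For $g\ge2$ we have
\[
2r-2-k=4g-4+n-(k-n).
\]
By Corollary~\ref{pointed} only the terms with $n\le k$ are non-zero, and each has dimension $O(g^{n-1}(k-n+1)^{2g})$, which is $O(k^r)$.

For $k=2$, the term with $n=1$ is given by Theorem~\ref{main}. The term with $n=2$ is contained in the dual of $H_c^{2g}(\M_{g,2};\R)$. Since $H_c^1(C-p)=H^1(C)$, the proof of Corollary~\ref{pointed} bounds its dimension by that of $H_c^{2g-1}(\M_{g,1};\mathbb H)$. This is zero by Lemma~\ref{reduce}.
\end{proof}

We finish by comparing $\K_g$ with its commutative counterpart. By Theorem~\ref{main} and \cite{CGP,W1}, the weight $g$ part of $\grt$ embeds in $\K_g$. The Deligne--Drinfeld conjecture, recently proved by OpenAI (see \cite{W2}), says that $\grt$ is free on one generator in each odd weight $3,5,7,\dots$.

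In low genus the embedding is onto. The group $H^2(\M_2)$ is zero, $H^6(\M_3)$ has dimension one \cite{Lo}, and $H^{10}(\M_4)$ is zero \cite{To}. So equations (K1)--(K3) have no non-zero solution of length $6$ or $10$, and a single line of solutions of length $8$, corresponding to the generator of weight three. Whether the embedding is onto for every $g$ is now a question about the two algebras $A_3$ and $A_4$, which we leave open.

\end{document}
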